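\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{introthm}{Theorem}
\newtheorem{introconj}{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\sP}{\mathscr P}
\newcommand{\sD}{\mathscr D}
\newcommand{\fG}{\mathfrak G}
\newcommand{\dia}[1]{\langle #1\rangle}
\newcommand{\smallmat}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}
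\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Division fields of elliptic curves and central values of $L$-series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime. We prove that a number field over which some elliptic curve has all its $p^n$-torsion rational has degree at least $c_pp^{2n}$, where $c_p>0$ depends only on $p$. The exponent is optimal, and is twice the one given by the Weil pairing. It follows that for an elliptic curve over a number field $F$, the $p$-primary torsion over $F(\mu_{p^\infty})$ has order $O_p([F:\Q]^2)$, which is also optimal. The proof uses a $p$-adic family of modular symbols to pass from central $L$-values in level one and large weight to Mordell--Weil groups in weight two and level a large power of $p$.
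\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $p$ be an odd prime, fixed throughout, and regard $\overline\Q$ as a subfield of both $\C$ and $\overline\Q_p$. For $N\geq 1$, put
\[
\delta(N):=\min\bigl\{[F:\Q]\;:\;E[N]\subset E(F)\text{ for some elliptic curve }E/F\bigr\}.
\]
For $N\geq 3$ this is the least degree over $\Q$ of a non-cuspidal point on the modular curve of full level $N$. The Weil pairing, and the elliptic curves over $\Q$ with complex multiplication, give respectively
\[
\varphi(N)\leq\delta(N)\leq 2N^2.
\]

The torsion subgroup of an elliptic curve over a number field of degree $d$ is expected to have order $O(d\log\log d)$. This is a theorem of Clark--Pollack \cite{CP} for CM curves. For the other curves, Hindry--Silverman \cite{HS} asked whether an even smaller bound holds; see \cite{Bo} for a recent discussion. The expected bound would imply that the upper estimate for $\delta(N)$ is essentially the true one.

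\begin{introconj}\label{conj}
We have $\delta(N)=N^{2+o(1)}$ as $N\to\infty$.
\end{introconj}

The bound $O(d\log d)$ proved in \cite{HS} gives the predicted inequality for curves with integral $j$-invariant. For arbitrary curves, the bounds of Merel \cite{Me} and Parent \cite{Pa} are at least exponential in $d$, and say less about $\delta(N)$ than the Weil pairing does. Merel--Stein \cite{MS} studied whether $\delta(N)$ can equal $\varphi(N)$ for prime $N$. We know of no published bound $\delta(N)\geq N^{1+\eta}$, with $\eta>0$, along any infinite sequence of levels. For $N=p^n$ such a bound cannot come from a local argument at $p$, because the Tate curve with parameter $p^{p^n}$ has all its $p^n$-torsion rational over $\Q_p(\mu_{p^n})$.

We determine $\delta(p^n)$ up to a constant.

\begin{introthm}\label{introthm:A}
There is a constant $c_p>0$ such that for all $n\geq 1$,
\[
c_p\,p^{2n}\leq\delta(p^n)\leq 2\,p^{2n}.
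\]
In particular, Conjecture~\ref{conj} holds as $N$ runs through the powers of $p$.
\end{introthm}

The torsion of an elliptic curve over a cyclotomic tower is finite by a theorem of Ribet \cite{Ri}. For its $p$-primary part, Theorem~\ref{introthm:A} gives a uniform bound with the best possible exponent.

\begin{introthm}\label{introthm:B}
There is a constant $C_p$ such that for every number field $F$ and every elliptic curve $E/F$,
\[
\#E(F(\mu_{p^\infty}))[p^\infty]\leq C_p\,[F:\Q]^2.
\]
The exponent $2$ cannot be lowered.
\end{introthm}

The constants are not made explicit and we have no control on their dependence on $p$, so Conjecture~\ref{conj} is not proved here for general $N$.

Both results come from a statement about points of low degree. Let $X_n/\Q$ be the modular curve attached to the group of matrices $\smallmat ab0a$ modulo $p^n$. The matrix $\smallmat a001$ defines an automorphism $\dia{a}$ of $X_n$.

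\begin{introthm}\label{introthm:C}
There is a constant $c>0$, depending only on $p$, with the following property. For $n\geq 2$, every closed point of $X_n$ of degree at most $c\,p^{2n}$ which is neither a cusp nor a CM point is mapped to itself by $\dia{-1}$ or by $\dia{1+p^{n-1}}$.
\end{introthm}

If a correspondence of small degree kills the rational points of a Jacobian, it turns points of small degree into functions of small degree, and these are excluded by gonality bounds. This idea is in the spirit of Frey \cite{Fr}, and we take it from Derickx--Kamienny--Stein--Stoll \cite{DKSS}. The closest earlier work is that of Derickx--Stoll \cite{DS}, who apply it to torsion points of large prime order, assuming conjectures on the scarcity of newforms with unexpected central vanishing.

We construct a suitable correspondence unconditionally, in two steps. First we bound the number of weight two newforms of $p$-power level which have root number $+1$ and positive Mordell--Weil rank. If there were many, the $p$-adic family which they span would contain an eigenform of level one and weight divisible by $4$. That form would inherit a nonzero Selmer group, although its central $L$-value does not vanish. The passage between weight two and higher weight goes back to Hida and Greenberg--Stevens \cite{GS}, and to Emerton \cite{Em} in the non-ordinary setting. The use of Iwasawa algebras to count automorphic forms is due to Calegari--Emerton \cite{CE}.

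The first step leaves $O(p^n)$ possible exceptions on $X_n$, and we do not show that they are absent. However, only boundedly many belong to each character of $(\Z/p^n\Z)^\times$. The symmetric functions of their Hecke eigenvalues are then cyclotomic integers of bounded size, hence sums of boundedly many roots of unity. This principle is due to Cassels \cite{Ca} and Loxton \cite{Lo}, and was applied to Hecke eigenvalues by Hida \cite{Hi}. In the second step we realize these roots of unity by the automorphisms $\dia{a}$, so that one correspondence of bounded degree kills all the exceptions.

Sect.~\ref{sec:curves} collects what we need about the curves $X_n$, and Sect.~\ref{sec:selmer} what we need about $L$-values and Galois cohomology. The two steps are carried out in Sect.~\ref{sec:families} and Sect.~\ref{sec:annihilators}, and the three theorems are deduced in Sect.~\ref{sec:main}.

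\section{Modular curves}\label{sec:curves}

Put $\Gamma:=\SL_2(\Z)$, $G:=\PGL_2(\Z_p)$ and $G_n:=\PGL_2(\Z/p^n\Z)$, and let $G(n)$ be the kernel of $G\to G_n$. Let $U_n\subset G_n$ be the upper unipotent subgroup, and put $A_n:=(\Z/p^n\Z)^\times$. The letter $\ell$ denotes a prime different from $p$. We fix one odd such prime $\ell_0$, and write $T:=T_{\ell_0}$. All implied constants depend only on $p$.

\subsection{The curves $X_n$}

Let $\widetilde X_n$ be the compactified coarse moduli space of pairs $(E,\alpha)$, where $\alpha:(\Z/p^n\Z)^2\simeq E[p^n]$ is taken up to scalars. The group $G_n$ acts on the right, and $X_n=\widetilde X_n/U_n$. These curves are smooth and proper over $\Z[1/p]$ (see \cite{KM}), and the non-cuspidal part of $\widetilde X_n(\C)$ is $\Gamma\backslash(\mathfrak H\times G_n)$.

The curve $X_n$ has two geometric components. They are exchanged by Galois, and each is isomorphic over $\C$ to $X_1(p^n)$. Abramovich's theorem \cite{Ab} says that the complex gonality of a modular curve is at least $7/800$ times the index of its group in ${\rm PSL}_2(\Z)$. Hence every non-constant function on a geometric component of $X_n$ has degree at least
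\begin{equation}\label{eq:gonality}
\tfrac{7}{1600}(1-p^{-2})\,p^{2n}.
\end{equation}

Let $J_n:={\rm Pic}^0(X_n)$, an abelian variety over $\Q$. A $\Q$-rational divisor of degree zero has degree zero on both components, and so defines a point of $J_n(\Q)$. The operators $\dia{a}$, for $a\in A_n$, commute with the Hecke correspondences
\[
T_\ell(E,\alpha):=\sum_{C\subset E,\ \#C=\ell}(E/C,\ \alpha\bmod C),
\]
and all of these are defined over $\Q$.

\begin{lemma}\label{lem:torsion}
The operator $T-\ell_0-1$ kills $J_n(\Q)_{\rm tors}$.
\end{lemma}

\begin{proof}
As scalars act trivially, the Eichler--Shimura relation in characteristic $\ell_0$ reads $T={\rm Frob}+{\rm Ver}$. So $T-\ell_0-1$ kills $J_n(\F_{\ell_0})$. Since $\ell_0$ is odd, reduction is injective on $J_n(\Q)_{\rm tors}$ by \cite[Appendix]{Kz}.
\end{proof}

\begin{lemma}\label{lem:tree}
Let $P\in\Z[A_n][x]$ be a polynomial whose leading coefficient is a nonzero integer. Let $Z\neq0$ be a divisor on $X_{n,\overline\Q}$ whose support contains no cusp and no CM point. Then $P(T)Z\neq0$.
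\end{lemma}

\begin{proof}
The graph of $\ell_0$-isogenies between non-CM $j$-invariants is a disjoint union of $(\ell_0+1)$-regular trees. Each edge induces a bijection between the fibres of $X_n$ above its two ends.

Choose a tree meeting the image of the support of $Z$, and a root in it. Among the points of the support lying above this tree, let $x$ be one for which $j(x)$ is farthest from the root. Put $e:=\deg P$. Follow a path of length $e$ from $j(x)$ away from the root, and let $y$ be the image of $x$ along this path. A walk of length at most $e$ from the image of the support to $j(y)$ must be this very path. Therefore the multiplicity of $y$ in $P(T)Z$ is the leading coefficient of $P$ times the multiplicity of $x$ in $Z$.
\end{proof}

\subsection{Newforms}

Let $\mathcal N$ be the set of normalized newforms of weight two, trivial character and level a power of $p$. For $f\in\mathcal N$, let $A_f/\Q$ be the associated abelian variety, and let $\pi_f$ be the component at $p$ of the associated automorphic representation. There is a decomposition
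\begin{equation}\label{eq:decomp}
H_1(\widetilde X_n(\C),\C)\simeq\bigoplus_{f\in\mathcal N}\bigl(\pi_f^{G(n)}\bigr)^{\oplus2},
\end{equation}
in which $T_\ell$ acts on the $f$-part by $a_\ell(f)$. Correspondingly, $J_n$ is isogenous over $\Q$ to a product of varieties $A_f$, compatibly with the $T_\ell$. The $\Q$-subalgebra of ${\rm End}(J_n)\otimes\Q$ generated by the $T_\ell$ and the $\dia{a}$ is commutative and semisimple.

\begin{lemma}\label{lem:sign}
Let $n\geq2$, and let $\chi$ be an odd primitive character of $A_n$. Suppose that $H_1(X_n(\C),\C)$ contains a nonzero vector on which each $T_\ell$ acts by $a_\ell(f)$ and each $\dia{a}$ by $\chi(a)$. Then:
\begin{enumerate}
\item $f$ determines $\chi$ up to inversion;
\item $\dim\pi_f^{G(n)}=p^n+p^{n-1}$;
\item the root number of $f$ is $+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
After possibly inverting $\chi$, there is a nonzero vector in $\pi_f$ on which every $\smallmat abcd\in\GL_2(\Z_p)$ with $p^n\mid c$ acts by $\chi(a/d)$. Twist $\pi_f$ by an extension of $\chi^{-1}$ to $\Q_p^\times$. In the twist these matrices act on the vector by $\chi^{-2}(d)$, so the twist has conductor at most $p^n$. Its central character has conductor exactly $p^n$, because $p$ is odd and $n\geq2$. By the theory of local newforms \cite{Cas1}, the twist is a principal series with one unramified inducing character.

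Hence $\pi_f$ is the principal series $\pi(\mu,\mu^{-1})$ with $\mu|_{\Z_p^\times}=\chi$, which gives (1) and (2). The local root number at $p$ is $\mu(-1)=-1$. The one at infinity is $-1$, and all the others are $+1$.
\end{proof}

\section{Central values and Galois cohomology}\label{sec:selmer}

\subsection{Central values in level one}

The next statement is the non-vanishing in Zagier's central period conjecture, which is the subject of a recent preprint of Jin \cite{Ji}. The Shimura lift modulo $2$ is also applied to this problem in \cite{Pr}. We claim no novelty for the statement, and include a proof for completeness.

\begin{theorem}\label{thm:level-one}
Let $g\in S_k(\Gamma)$ be a normalized eigenform, with $4\mid k$. Then $L(g,k/2)\neq0$.
\end{theorem}

\begin{proof}
Put $\kappa:=k/2$. Let $h=\sum c(m)q^m$ be an eigenform corresponding to $g$ in Kohnen's plus space of weight $\kappa+1/2$ and level $4$, with coefficients in the ring of integers of a number field. By \cite[Thm.~1]{KZ}, for every positive fundamental discriminant $D$, including $D=1$, we have $c(D)\neq0$ if and only if $L(g,\chi_D,\kappa)\neq0$. Since $g$ has root number $+1$, \cite[Thm.~B]{FH} provides a positive fundamental discriminant $D\equiv1\pmod 8$ with $L(g,\chi_D,\kappa)\neq0$. So
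\[
h_1:=\sum_{m\equiv1\ (8)}c(m)q^m
\]
is a nonzero cusp form on $\Gamma_0(256)$. It satisfies $T(l^2)h_1=a_l(g)h_1$ for all odd primes $l$.

Fix a prime above $2$, and rescale $h$ so that $h_1$ is integral at this prime with nonzero reduction $\bar h_1\in\overline\F_2[[q]]$. The series $\theta=\sum_{m\in\Z}q^{m^2}$ is congruent to $1$ modulo $2$, and $h_1\theta^3\in S_{\kappa+2}(\Gamma_0(256))$. Forms on $\Gamma_0(2^s)$ are $2$-adic modular forms of level one \cite[Thm.~5.4]{Se}. Hence $\bar h_1\in\overline\F_2[\Delta]$, where $\Delta=\sum_{m\geq0}q^{(2m+1)^2}$. The exponents occurring in $\Delta^i$ are congruent to $i$ modulo $8$. So $\bar h_1$ is a combination of powers $\Delta^i$ with $i\equiv1\pmod8$.

Modulo $2$, the operator $T(l^2)$ and the square of the integral weight operator $T_l$ act on $q$-expansions in the same way. Both replace $c(m)$ by
\[
c(l^2m)+\mathbf 1_{l\nmid m}\,c(m)+c(m/l^2).
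\]
The $T_l$ are locally nilpotent on $\F_2[\Delta]$, so $a_l(g)$ reduces to zero. Thus $T_3^2\bar h_1=T_5^2\bar h_1=0$.

By Nicolas--Serre \cite{NS}, the span of the odd powers of $\Delta$ has a basis $m(a,b)$, with $a,b\geq0$, such that $T_3m(a,b)=m(a-1,b)$ and $T_5m(a,b)=m(a,b-1)$, where terms with a negative index are zero. The four basis elements with $a,b\leq1$ are $\Delta,\Delta^3,\Delta^5,\Delta^7$. It follows that $\bar h_1$ is a nonzero multiple of $\Delta$. So $c(1)\neq0$.
\end{proof}

\subsection{Selmer groups}

Let $G_{\Q,S}$ be the Galois group of the maximal extension of $\Q$ unramified outside $S=\{p,\infty\}$. Let $f$ be a newform of even weight $k$, trivial character and level dividing a power of $p$. We write $(\rho_f,V_f)$ for the two-dimensional $\overline\Q_p$-representation of $G_{\Q,S}$ with cyclotomic determinant and
\[
\tr\rho_f({\rm Frob}_\ell)=\ell^{1-k/2}a_\ell(f).
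\]
It is irreducible. Put $h^1(f):=\dim H^1(G_{\Q,S},V_f)$. The Bloch--Kato Selmer group ${\rm Sel}(V_f)$ is a subspace of this cohomology group.

\begin{definition}
Let $\cE$ be the set of $f\in\mathcal N$ which have root number $+1$ and for which $A_f(\Q)$ is infinite.
\end{definition}

\begin{proposition}\label{prop:h1}
\begin{enumerate}
\item If $f\in\cE$, then $h^1(f)\geq2$.
\item If $g\in S_k(\Gamma)$ is a normalized eigenform with $4\mid k$, then $h^1(g)\leq1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The space $A_f(\Q)\otimes\Q$ is a nonzero vector space over the Hecke field of $f$, so ${\rm Sel}(V_f)\neq0$ by Kummer theory. Nekov\'a\v r's parity theorem \cite[Thm.~B]{Ne} says that, for odd $p$ and any newform of weight two and trivial character, $\dim{\rm Sel}(V_f)\equiv{\rm ord}_{s=1}L(f,s)\pmod2$. So $\dim{\rm Sel}(V_f)\geq2$.

(2) Kato's theorem \cite[Thm.~14.2]{Ka} says that $L(g,k/2)\neq0$ implies ${\rm Sel}(V_g)=0$, for every $p$. By Theorem~\ref{thm:level-one}, the group $H^1(G_{\Q,S},V_g)$ therefore injects into $H^1(\Q_p,V_g)/H^1_{\rm f}(\Q_p,V_g)$. The representation $V_g$ is crystalline and pure of weight $-1$, and $V_g\simeq V_g^*(1)$, so its local $H^0$ and $H^2$ vanish. Hence $\dim H^1(\Q_p,V_g)=2$ and $\dim H^1_{\rm f}(\Q_p,V_g)=1$.
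\end{proof}

\subsection{Semicontinuity}

For $f\in\mathcal N$, let $\cO_f$ be the ring of integers of the finite extension of $\Q_p$ generated by the coefficients of $f$. Let
\[
R\subset\prod_{f\in\cE}\cO_f
\]
be the closed $\Z_p$-subalgebra generated by the elements $T_\ell:=(a_\ell(f))_f$, the product being given the product topology.

\begin{proposition}\label{prop:closed}
Let $g\in S_k(\Gamma)$ be a normalized eigenform with $4\mid k$. There is no continuous $\Z_p$-algebra homomorphism $\xi:R\to\overline\Q_p$ with $\xi(T_\ell)=\ell^{1-k/2}a_\ell(g)$ for all $\ell$.
\end{proposition}

\begin{proof}
The forms in $\mathcal N$ give only finitely many systems of eigenvalues modulo $p$; the reason is recalled in Remark~\ref{rem:finite}. Let $L$ be the number field cut out by the semisimplified reductions of $\rho_g$ and of all the $\rho_f$ with $f\in\cE$. Let $\fG$ be the Galois group over $\Q$ of the maximal pro-$p$ extension of $L$ unramified outside $S$. It is topologically generated by finitely many elements $\gamma_1,\dots,\gamma_s$, and we may take $s\geq2$.

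Each of these representations $V$ factors through $\fG$. We have $H^1(\fG,V)=H^1(G_{\Q,S},V)$, because the kernel of $G_{\Q,S}\to\fG$ has no nontrivial pro-$p$ quotient. Continuous cocycles with values in $V$ are the continuous homomorphisms to $V$ from the augmentation ideal of $\Z_p[[\fG]]$, which is generated as a left ideal by the $\gamma_i-1$. So
\[
Z^1(\fG,V)=\Bigl\{(v_i)\in V^s:\ \sum_ib_iv_i=0\text{ whenever }\sum_ib_i(\gamma_i-1)=0\text{ in }\Z_p[[\fG]]\Bigr\}.
\]
This space has dimension $2+\dim H^1(\fG,V)$.

Choose finitely many relations $(b_i)$ which cut out $Z^1(\fG,V_g)$, and let $B$ be the $s'\times s$ matrix having them as rows. By Proposition~\ref{prop:h1},
\[
\rank\rho_g(B)\geq2s-3,\qquad\rank\rho_f(B)\leq2s-4\quad(f\in\cE).
\]
Put $\nu:=2s-3$. Since $\rho_g$ is irreducible, $\rho_g(\Z_p[\fG])$ is an additive subgroup spanning ${\rm M}_2(\overline\Q_p)$, and so it is Zariski dense. We can therefore find an $s\times s'$ matrix $C$ over $\Z_p[\fG]$ such that
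\[
\tr\wedge^\nu\rho_g(CB)\neq0,\qquad\text{whereas}\qquad\tr\wedge^\nu\rho_f(CB)=0\quad(f\in\cE).
\]

Let $\beta_i\in\Z_p[[\fG]]$ be the sum of the diagonal entries of $(CB)^i$. By Newton's identities there is a polynomial $\Phi$ with integer coefficients, independent of $\rho$, such that
\[
\nu!\,\tr\wedge^\nu\rho(CB)=\Phi\bigl(\tr\rho(\beta_1),\dots,\tr\rho(\beta_\nu)\bigr).
\]
By Chebotarev's theorem, $t(\beta):=(\tr\rho_f(\beta))_f$ defines a continuous map $t:\Z_p[[\fG]]\to R$. If $\xi$ existed, the same theorem would give $\xi\circ t=\tr\rho_g$. The element $\Phi(t(\beta_1),\dots,t(\beta_\nu))$ of $R$ has all its components zero, but its image under $\xi$ would be nonzero.
\end{proof}

\section{$p$-adic families of modular symbols}\label{sec:families}

\subsection{The Iwasawa algebra}

Put $\Lambda:=\Z_p[[G]]$ and $\Lambda_1:=\Z_p[[G(1)]]$. The group $G(1)$ is uniform of dimension $3$. So $\Lambda_1$ is a left and right Noetherian domain \cite{La}, and $\Lambda$ is free of finite rank over it. We call a finitely generated $\Lambda$-module \emph{torsion} if it is torsion over $\Lambda_1$.

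\begin{theorem}\label{thm:iwasawa}
\begin{enumerate}
\item If $M$ is a finitely generated torsion $\Lambda$-module, then its coinvariants satisfy $\rank_{\Z_p}M_{G(n)}\leq C(M)\,p^{2n}$ for all $n\geq1$, for some constant $C(M)$.
\item The ring $\Lambda$ is prime: if $y,y'\neq0$, then $y\Lambda y'\neq0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) is due to Harris \cite{Ha}; see also \cite[Thm.~2.1]{BLLS}. By \cite[Thm.~A]{AB}, the completed group algebra over $\F_p$ of a compact $p$-adic analytic group is prime if the group has no nontrivial finite normal subgroup. A finite normal subgroup of $G$ is centralized by an open subgroup, and hence is trivial. Part (2) follows on dividing $y$ and $y'$ by suitable powers of $p$.
\end{proof}

For $m\geq0$, let $\sP_m:={\rm Sym}^{2m}(\Q_p^2)\otimes\det^{-m}$. It is a continuous representation of $G$, and so a $\Lambda$-module. It corresponds to modular forms of weight $2m+2$, which is divisible by $4$ exactly when $m$ is odd.

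\begin{lemma}\label{lem:faithful}
A nonzero element of $\Lambda$ acts nontrivially on $\sP_m$ for some odd $m$.
\end{lemma}

\begin{proof}
Let $\mathfrak a$ be the two-sided ideal of elements killing $\sP_m$ for all odd $m$. Let $U\subset G$ be the upper unipotent subgroup. The map
\[
\smallmat abcd\longmapsto(ad-bc)^{-1}(c^2,cd,d^2)
\]
embeds $U\backslash G$ as a compact subset of $\Z_p^3$. It turns left multiplication by $\iota:=\smallmat{-1}001$ into multiplication by $-1$. The homogeneous polynomials of degree $m$ restrict to a space of functions which is isomorphic to $\sP_m$ under right translation. Polynomials are dense in the continuous $\Q_p$-valued functions on a compact subset of $\Z_p^3$. Hence $\mathfrak a$ kills every continuous function on $U\backslash G$ which is odd under $\iota$.

In particular, for every odd character $\chi$ of $A_n$, the ideal $\mathfrak a$ kills the representation $I(\chi)$ of $G_n$ induced from $\smallmat ab0d\mapsto\chi(a/d)$. For $n\geq2$ and primitive $\chi$, Mackey's formula shows that $I(\chi)$ is irreducible, of dimension $p^n+p^{n-1}$, and that it determines $\chi$ up to inversion (cf.\ \cite{Cas2}). There are $\gg p^n$ such representations, and $(\Lambda/\mathfrak a)_{G(n)}\otimes\overline\Q_p$ surjects onto the product of their endomorphism algebras. So $(\Lambda/\mathfrak a)_{G(n)}$ has rank $\gg p^{3n}$. By Theorem~\ref{thm:iwasawa}(1), the module $\Lambda/\mathfrak a$ is not torsion.

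Suppose that $\mathfrak a\neq0$. By Goldie's theorem, a nonzero two-sided ideal in a prime Noetherian ring contains a regular element $y$. Then $\Lambda y\simeq\Lambda$ has the same rank over $\Lambda_1$ as $\Lambda$. So $\Lambda/\mathfrak a$ is torsion, which is a contradiction.
\end{proof}

\subsection{Modular symbols with coefficients in measures}

Let $\sD$ be the group of divisors of degree zero on $\mathbf P^1(\Q)$. It is a cyclic $\Z[\Gamma]$-module. We consider the cyclic left $\Lambda$-module
\[
\cH:=\Lambda\otimes_{\Z[\Gamma]}\sD,
\]
which is compact as a quotient of $\Lambda$. Write $\Gamma\smallmat100\ell\Gamma=\coprod_i\Gamma\alpha_i$. The formulas
\[
T_\ell(\lambda\otimes D):=\sum_i\lambda\alpha_i^{-1}\otimes\alpha_iD,\qquad w_\infty(\lambda\otimes D):=\lambda\iota\otimes\iota D
\]
define commuting $\Lambda$-linear endomorphisms of $\cH$, with $w_\infty^2=1$. We use two kinds of specializations of $\cH$.

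In weight two, the classical theory of modular symbols gives
\[
\cH_{G(n)}\otimes\overline\Q_p=\overline\Q_p[G_n]\otimes_{\Z[\Gamma]}\sD\simeq H_1(\widetilde X_n(\C),{\rm cusps};\overline\Q_p),
\]
compatibly with the $T_\ell$. For $f\in\mathcal N$, let $H_{n,f}$ be the $f$-eigenspace. Eisenstein and cuspidal systems of eigenvalues are distinct, so $H_{n,f}$ is canonically a direct summand, and it is described by \eqref{eq:decomp}. The operator $w_\infty$ comes from an antiholomorphic involution. So its two eigenspaces satisfy
\begin{equation}\label{eq:pm}
\dim H_{n,f}^+=\dim H_{n,f}^-=\dim\pi_f^{G(n)}.
\end{equation}

In weight $k=2m+2\geq4$, we have
\begin{equation}\label{eq:weight-k}
\Hom_\Lambda(\cH,\sP_m)=\Hom_\Gamma(\sD,\sP_m)=H^1_c(\Gamma,\sP_m)
\end{equation}
by \cite[Prop.~4.2]{AS}. By the Eichler--Shimura isomorphism, the systems of eigenvalues in this space are $T_\ell\mapsto\ell^{-m}a_\ell(g)$ for the normalized eigenforms $g\in S_k(\Gamma)$, together with one Eisenstein system. The generalized eigenspace of the latter is a line.

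\begin{remark}\label{rem:finite}
The finite $\Z_p$-module $\cH_{G(n)}$ is the direct sum of its localizations at the maximal ideals of its Hecke algebra. As $G(1)$ is a pro-$p$ group, each nonzero summand has nonzero $G(1)$-coinvariants modulo $p$. So every system of eigenvalues modulo $p$ coming from $\mathcal N$ already occurs in the finite group $\cH_{G(1)}/p$, and there are only finitely many of them.
\end{remark}

\subsection{Counting the forms in $\cE$}

\begin{theorem}\label{thm:count}
There is a constant $C$, depending only on $p$, such that for all $n\geq1$,
\[
\sum_{f\in\cE}\dim\pi_f^{G(n)}\leq C\,p^{2n}.
\]
\end{theorem}

\begin{proof}
Let $M$ be the image of $\cH$ in $\prod_{n}\prod_{f\in\cE}H_{n,f}$. It is a cyclic $\Lambda$-module. It is compact, hence closed, and its topology is the quotient topology from $\Lambda$. The ring $\prod_{f\in\cE}\cO_f$ acts continuously on the product, and $M$ is stable under the $T_\ell$. Hence $R$ acts continuously on $M$, and this action commutes with $\Lambda$.

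Decompose $M=M^+\oplus M^-$ under $w_\infty$. For each sign, $M^\pm_{G(n)}\otimes\overline\Q_p$ surjects onto $\bigoplus_{f\in\cE}H^\pm_{n,f}$. By \eqref{eq:pm} and Theorem~\ref{thm:iwasawa}(1), it suffices to prove that one of $M^+$ and $M^-$ is torsion.

Suppose that neither is. Then each admits a nonzero $\Lambda_1$-linear map to the skew field of fractions of $\Lambda_1$. Clearing denominators on the right, we obtain nonzero $\Lambda_1$-linear maps $\psi_1^\pm:M^\pm\to\Lambda_1$. The maps
\[
\psi^\pm:M^\pm\longrightarrow\Lambda,\qquad\psi^\pm(x):=\sum_{\gamma\in G/G(1)}\gamma\,\psi_1^\pm(\gamma^{-1}x)
\]
are $\Lambda$-linear and nonzero. Choose nonzero elements $y^\pm$ in their images.

By Theorem~\ref{thm:iwasawa}(2), there is $\lambda\in\Lambda$ with $y^+\lambda y^-\neq0$. By Lemma~\ref{lem:faithful}, there is an odd $m$ such that this element acts nontrivially on $\sP_m$. So there are $v^\pm\in\sP_m$ with $y^\pm v^\pm\neq0$, and $x\mapsto\psi^\pm(x)v^\pm$ is a nonzero element of $\Hom_\Lambda(M^\pm,\sP_m)$. It follows that
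\[
\dim\Hom_\Lambda(M,\sP_m)\geq2.
\]

The space on the left is a Hecke-stable subspace of \eqref{eq:weight-k}. As its dimension is at least two, over $\overline\Q_p$ it contains an eigenvector belonging to a cusp form $g$ of weight $2m+2\equiv0\pmod4$. Every $\Lambda$-linear map $M\to\sP_m$ is continuous, so $R$ acts continuously on $\Hom_\Lambda(M,\sP_m)$. By density, $R$ acts on this eigenvector through a continuous homomorphism $\xi$ with $\xi(T_\ell)=\ell^{-m}a_\ell(g)$. This contradicts Proposition~\ref{prop:closed}.
\end{proof}

\section{Annihilators of Mordell--Weil groups}\label{sec:annihilators}

In this section $n\geq2$, and $u:=1+p^{n-1}\in A_n$. The element $u$ has order $p$, and a character $\chi$ of $A_n$ is primitive if and only if $\chi(u)\neq1$. For an element of $\Z[A_n]$, or a divisor on $X_{n,\overline\Q}$, we write $\Vert\cdot\Vert$ for the sum of the absolute values of its coefficients.

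\subsection{Short elements of the group ring}

The form of the Cassels--Loxton principle that we need has a direct proof.

\begin{lemma}\label{lem:short}
Suppose given an algebraic integer $c(\chi)$ for each primitive character $\chi$ of $A_n$. Assume that $|c(\chi)|\leq B$, and that $c(\chi^\sigma)=c(\chi)^\sigma$ for all $\sigma\in{\rm Gal}(\overline\Q/\Q)$. Then there is $\beta\in\Z[A_n]$ with $\Vert\beta\Vert\leq p^4B^2$ such that
\[
\chi(\beta)=p(p-1)\,c(\chi)
\]
for all primitive $\chi$.
\end{lemma}

\begin{proof}
Put $\beta:=\sum_ab(a)\dia{a}$, where
\[
b(a):=p^{2-n}\sum_{\chi\text{ primitive}}c(\chi)\chi(a)^{-1}.
\]
As $\#A_n=p^{n-1}(p-1)$, Fourier inversion gives the required values $\chi(\beta)$, and $\chi(\beta)=0$ for imprimitive $\chi$.

A primitive $\chi$ has order $tp^{n-1}$ with $t\mid p-1$. Its Galois orbit contributes to the sum the trace of an element of $\Z[\mu_{tp^{n-1}}]$. The trace of a root of unity from $\Q(\mu_{tp^{n-1}})$ to $\Q(\mu_{tp})$ is either zero or $p^{n-2}$ times that root of unity. Hence every $b(a)$ is an integer. By Parseval's identity,
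\[
\Vert\beta\Vert\leq\sum_ab(a)^2=\frac1{\#A_n}\sum_\chi|\chi(\beta)|^2\leq p^4B^2.\qedhere
\]
\end{proof}

\subsection{A correspondence of bounded degree}

Put $\epsilon:=(1-\dia{-1})(1-\dia{u})$.

\begin{proposition}\label{prop:annihilator}
There are a constant $C'$, depending only on $p$, and polynomials $P_n\in\Z[A_n][x]$ with leading coefficient $p(p-1)$, such that:
\begin{enumerate}
\item $\Vert P_n(T)Z\Vert\leq C'\Vert Z\Vert$ for every divisor $Z$ on $X_{n,\overline\Q}$;
\item for every $\Q$-rational divisor $D$ on $X_n$, the divisor $P_n(T)\epsilon D$ is principal on each geometric component.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Xi$ be the set of pairs $(f,\chi)$, with $f\in\mathcal N$ and $\chi$ odd and primitive, which occur as joint systems of eigenvalues in $J_n(\Q)\otimes\C$. This set is stable under Galois conjugation. Each pair in $\Xi$ also occurs in $H_1(X_n(\C),\C)$, and has $A_f(\Q)$ infinite. So $f\in\cE$ by Lemma~\ref{lem:sign}(3). The other two parts of that lemma, together with Theorem~\ref{thm:count}, give
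\[
\#\Xi\leq2C\,p^n.
\]
Let $e(\chi)$ be the number of $f$ with $(f,\chi)\in\Xi$. It is constant on Galois orbits, and a primitive $\chi$ has at least $p^{n-2}(p-1)$ conjugates. So $e(\chi)\leq e$ for some positive integer $e$ depending only on $p$.

For primitive $\chi$, write
\[
x^{e-e(\chi)}\prod_{f:\,(f,\chi)\in\Xi}\bigl(x-a_{\ell_0}(f)\bigr)=x^e+\sum_{i<e}c_i(\chi)x^i.
\]
Since $|a_{\ell_0}(f)|\leq2\sqrt{\ell_0}$, Lemma~\ref{lem:short} applies to each $c_i$ with $B=(1+2\sqrt{\ell_0})^e$. Let $\beta_i$ be the resulting element of $\Z[A_n]$, and put
\[
Q_n(x):=p(p-1)x^e+\sum_{i<e}\beta_ix^i,\qquad P_n(x):=(x-\ell_0-1)\,Q_n(x).
\]
We have $\Vert TZ\Vert\leq(\ell_0+1)\Vert Z\Vert$ and $\Vert\beta_iZ\Vert\leq p^4B^2\Vert Z\Vert$. This proves (1).

The divisor $\epsilon D$ is rational of degree zero. Its class in $J_n(\Q)$ is killed by $1+\dia{-1}$ and by $1+\dia{u}+\dots+\dia{u}^{p-1}$. Its image in $J_n(\Q)\otimes\C$ is therefore a sum of eigenvectors belonging to pairs in $\Xi$, and $Q_n(T)$ kills each of them. So the class of $Q_n(T)\epsilon D$ is a rational torsion point, and (2) follows from Lemma~\ref{lem:torsion}.
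\end{proof}

\section{Main results}\label{sec:main}

\subsection{Points of low degree}

\begin{proof}[Proof of Theorem~\ref{introthm:C}]
Let $D$ be a closed point of $X_n$ which is neither a cusp nor a CM point, viewed as a rational divisor. By Proposition~\ref{prop:annihilator}, the divisor $Z:=P_n(T)\epsilon D$ is principal on each geometric component, and $\Vert Z\Vert\leq4C'\deg D$. Choose $c>0$ so small that $4C'c<\frac7{1600}(1-p^{-2})$. If $\deg D\leq c\,p^{2n}$, then $Z=0$ by \eqref{eq:gonality}. Lemma~\ref{lem:tree} gives $\epsilon D=0$, that is,
\[
D+\dia{-u}D=\dia{-1}D+\dia{u}D.
\]
All four terms are closed points, so $D=\dia{-1}D$ or $D=\dia{u}D$.
\end{proof}

\subsection{Division fields}

\begin{proof}[Proof of Theorem~\ref{introthm:A}]
Let $E/\Q$ have complex multiplication by the ring of integers $\cO_K$ of an imaginary quadratic field $K$. Then ${\rm Gal}(K(E[p^n])/K)$ embeds in $(\cO_K/p^n)^\times$, which gives the upper bound.

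For the lower bound, let $E/F$ be any elliptic curve with $E[p^n]\subset E(F)$. If $E$ has complex multiplication by an order in $K$, then $FK$ contains the ray class field of $K$ of conductor $p^n$ (see \cite{CP,BC}). Hence
\[
[F:\Q]\geq[FK:K]\geq\tfrac16\#(\cO_K/p^n)^\times\geq\tfrac16\varphi(p^n)^2.
\]

Assume from now on that $E$ has no complex multiplication. Put $F_0:=\Q(j(E))$, and choose a curve $E_0/F_0$ with the same $j$-invariant. Let $H_n\subset\GL_2(\Z/p^n\Z)$ be the image of Galois on $E_0[p^n]$, in a fixed basis of the Tate module, and put
\[
d_n:=[F_0(E_0[p^n]):\Q]=[F_0:\Q]\cdot\#H_n.
\]
The curves $E$ and $E_0$ become isomorphic over an extension of $F$ of degree at most two, so $d_n\leq2[F:\Q]$. With $c$ as in Theorem~\ref{introthm:C}, put
\[
c':=\min\bigl\{c,\ (p-1)^2/(2p^5)\bigr\}.
\]
We prove by induction that $d_n\geq c'p^{2n}$ for all $n\geq1$. This holds for $n=1$, since $c'p^2\leq1$. For $n\geq2$ we may assume that
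\[
d_n<p^2d_{n-1}\qquad\text{and}\qquad d_n<c\,p^{2n},
\]
as otherwise there is nothing to prove. Let $\overline H\subset G_n$ be the projective image of $H_n$.

\smallskip
\emph{Step 1: the kernel of $\overline H\to G_1$ is cyclic.}
Let $H'$ be the kernel of $H_n\to H_1$, which is a $p$-group. As $p$ is odd, its elements of order $p$ lie in the kernel of $H_n\to H_{n-1}$. The latter has order $d_n/d_{n-1}$, which is $1$ or $p$. A $p$-group of odd order with at most one subgroup of order $p$ is cyclic, so $H'$ is cyclic. In the group of elements of $H_n$ which are scalar modulo $p$, the index of $H'$ divides $p-1$. So $H'$ surjects onto the $p$-group $\ker(\overline H\to G_1)$, which is therefore cyclic.

Consequently, the kernel of $\overline H\to G_{n-1}$ is either trivial or generated by an element $1+p^{n-1}Y$, with $Y$ non-scalar modulo $p$.

\smallskip
\emph{Step 2: $\overline H$ contains at least $\varphi(p^n)/2$ involutions.}
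By a line we mean a cyclic subgroup of order $p^n$ in $(\Z/p^n\Z)^2$. The geometric points of $X_n$ above $j(E)$ are the cosets $\gamma U_n$ with $\gamma\in G_n$. The Galois group of $F_0$ acts on them through left multiplication by $\overline H$, so they all have degree at most $d_n$.

By Theorem~\ref{introthm:C}, the point $\gamma U_n$ is Galois conjugate to its image under $\dia{a}$, for $a=-1$ or $a=u$. An automorphism realizing this conjugacy fixes $j(E)$. So there is $h\in\overline H$ with
\[
\gamma^{-1}h\gamma=\smallmat ab01.
\]
This element stabilizes the line $L$ spanned by the first column of $\gamma$. Every line arises in this way from some $\gamma$.

Suppose that $a=u$. Then $h\neq1$ and $\gamma^{-1}h^p\gamma=\smallmat1{pb}01$. If $pb=0$, then $h$ lies in the kernel of $\overline H\to G_{n-1}$. If not, a suitable power of $h^p$ is a nontrivial element of this kernel. In both cases the kernel is nontrivial and its generator $1+p^{n-1}Y$ stabilizes $L$. This means that $L$ reduces modulo $p$ to an eigenline of $Y$.

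The matrix $Y$ has at most two eigenlines among the $p+1$ lines modulo $p$. So $a=-1$ for at least $(p-1)p^{n-1}=\varphi(p^n)$ lines $L$. For these, $h$ is an involution conjugate to $\smallmat{-1}001$, and such an element stabilizes exactly two lines. This proves the claim.

\smallskip
\emph{Step 3: conclusion.}
As $\#G_1<p^3$, at least $\varphi(p^n)/(2p^3)$ of these involutions have the same image in $G_1$. If $s$ and $s'$ are two of them, then $ss'$ has odd order. So $s$ and $s'$ are conjugate in the group which they generate, and $ss'$ is a commutator in $\overline H$. Fixing $s$ and varying $s'$, we see that the commutator subgroup of $\overline H$ has order at least $\varphi(p^n)/(2p^3)$.

The commutator subgroup of $H_n$ surjects onto that of $\overline H$, and it is contained in $\SL_2(\Z/p^n\Z)$. By the Weil pairing, its fixed field contains $\mu_{p^n}$. Hence
\[
d_n\geq\varphi(p^n)\cdot\frac{\varphi(p^n)}{2p^3}\geq c'p^{2n}.
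\]
This completes the induction. The theorem holds with $c_p:=c'/2$, a value which also covers the CM case.
\end{proof}

\subsection{Torsion in cyclotomic towers}

\begin{proof}[Proof of Theorem~\ref{introthm:B}]
Put $F_\infty:=F(\mu_{p^\infty})$ and $d:=[F:\Q]$. It suffices to bound the order of $W:=E(F_\infty)[p^s]$ independently of $s$. Choose a basis $e_1,e_2$ of $T_pE$ and integers $0\leq a\leq b$ such that $W$ is generated by $p^{-b}e_1$ and $p^{-a}e_2$ modulo $T_pE$. Put $m:=\lfloor(a+b)/2\rfloor$, so that $a\leq m\leq b$.

The group $p^{a+b-m}W$ is generated by $p^{a-m}e_1$, and it is stable under the Galois group of $F$. Let $E'/F$ be the quotient of $E$ by this group. Its Tate module has basis $e_1':=p^{a-m}e_1$ and $e_2$. If $\sigma$ fixes $F_\infty$, then $(\sigma-1)e_1\in p^bT_pE$ and $(\sigma-1)e_2\in p^aT_pE$. Hence
\[
(\sigma-1)e_1'\in p^mT_pE',\qquad(\sigma-1)e_2\in p^m\Z_pe_1'+\Z_pe_2.
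\]
So $\sigma$ acts on $E'[p^m]$ by a matrix $\smallmat100\ast$. Its determinant is $1$, and therefore $E'[p^m]\subset E'(F_\infty)$.

The extension $F(E'[p^m])/F$ is thus cyclic. An element of $\GL_2(\Z/p^m\Z)$ has order at most $p^{m+1}$, so Theorem~\ref{introthm:A} gives
\[
c_p\,p^{2m}\leq[F(E'[p^m]):\Q]\leq p^{m+1}d.
\]
This also holds for $m=0$, since $c_p\leq1$. We conclude that $\#W\leq p^{2m+1}\leq p^3c_p^{-2}d^2$.

For the optimality of the exponent, let $E/\Q$ have complex multiplication by $\cO_K$. Let $F$ be the subfield of $K(E[p^n])$ fixed by those elements of ${\rm Gal}(K(E[p^n])/K)$ which act as scalars in $1+p\Z_p$. Then $[F:\Q]\leq2p^{n+1}$. Such a scalar has determinant $1$ modulo $p^n$ only if it is trivial modulo $p^n$. So $E[p^n]\subset E(F_\infty)$, and
\[
\#E(F_\infty)[p^\infty]\geq p^{2n}\geq\frac{[F:\Q]^2}{4p^2}.
\]
Letting $n\to\infty$ shows that no smaller exponent is possible.
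\end{proof}

\begin{thebibliography}{DKSS}

\bibitem[Ab]{Ab} D.~Abramovich, \emph{A linear lower bound on the gonality of modular curves}, Internat. Math. Res. Notices (1996), no.~20, 1005--1011.

\bibitem[AB]{AB} K.~Ardakov and K.~A. Brown, \emph{Primeness, semiprimeness and localisation in Iwasawa algebras}, Trans. Amer. Math. Soc. \textbf{359} (2007), 1499--1515.

\bibitem[AS]{AS} A.~Ash and G.~Stevens, \emph{Modular forms in characteristic $\ell$ and special values of their $L$-functions}, Duke Math. J. \textbf{53} (1986), 849--868.

\bibitem[BLLS]{BLLS} N.~Bergeron, P.~Linnell, W.~L\"uck and R.~Sauer, \emph{On the growth of Betti numbers in $p$-adic analytic towers}, Groups Geom. Dyn. \textbf{8} (2014), 311--329.

\bibitem[Bo]{Bo} A.~Bourdon, \emph{On the finiteness of isolated $j$-invariants for $X_1(N)$}, arXiv:2608.19354.

\bibitem[BC]{BC} A.~Bourdon and P.~L. Clark, \emph{Torsion points and Galois representations on CM elliptic curves}, Pacific J. Math. \textbf{305} (2020), 43--88.

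\bibitem[CE]{CE} F.~Calegari and M.~Emerton, \emph{Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms}, Ann. of Math. \textbf{170} (2009), 1437--1446.

\bibitem[Cas1]{Cas1} W.~Casselman, \emph{On some results of Atkin and Lehner}, Math. Ann. \textbf{201} (1973), 301--314.

\bibitem[Cas2]{Cas2} W.~Casselman, \emph{The restriction of a representation of $\GL_2(k)$ to $\GL_2(\mathfrak o)$}, Math. Ann. \textbf{206} (1973), 311--318.

\bibitem[Ca]{Ca} J.~W.~S. Cassels, \emph{On a conjecture of R.~M. Robinson about sums of roots of unity}, J. Reine Angew. Math. \textbf{238} (1969), 112--131.

\bibitem[CP]{CP} P.~L. Clark and P.~Pollack, \emph{The truth about torsion in the CM case}, C. R. Math. Acad. Sci. Paris \textbf{353} (2015), 683--688.

\bibitem[DKSS]{DKSS} M.~Derickx, S.~Kamienny, W.~Stein and M.~Stoll, \emph{Torsion points on elliptic curves over number fields of small degree}, Algebra Number Theory \textbf{17} (2023), 267--308.

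\bibitem[DS]{DS} M.~Derickx and M.~Stoll, \emph{Prime order torsion on elliptic curves over number fields, Part I: Asymptotics}, preprint (2025).

\bibitem[Em]{Em} M.~Emerton, \emph{On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms}, Invent. Math. \textbf{164} (2006), 1--84.

\bibitem[Fr]{Fr} G.~Frey, \emph{Curves with infinitely many points of fixed degree}, Israel J. Math. \textbf{85} (1994), 79--83.

\bibitem[FH]{FH} S.~Friedberg and J.~Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\GL(2)$}, Ann. of Math. \textbf{142} (1995), 385--423.

\bibitem[GS]{GS} R.~Greenberg and G.~Stevens, \emph{$p$-adic $L$-functions and $p$-adic periods of modular forms}, Invent. Math. \textbf{111} (1993), 407--447.

\bibitem[Ha]{Ha} M.~Harris, \emph{$p$-adic representations arising from descent on abelian varieties}, Compositio Math. \textbf{39} (1979), 177--245; correction, \textbf{121} (2000), 105--108.

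\bibitem[Hi]{Hi} H.~Hida, \emph{Hecke fields of analytic families of modular forms}, J. Amer. Math. Soc. \textbf{24} (2011), 51--80.

\bibitem[HS]{HS} M.~Hindry and J.~H. Silverman, \emph{Sur le nombre de points de torsion rationnels sur une courbe elliptique}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{329} (1999), 97--100.

\bibitem[Ji]{Ji} S.~Jin, \emph{Zagier's central period conjecture and determination of eigenforms by fixed quadratic twists}, arXiv:2612.28377.

\bibitem[Ka]{Ka} K.~Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque \textbf{295} (2004), 117--290.

\bibitem[Kz]{Kz} N.~M. Katz, \emph{Galois properties of torsion points on abelian varieties}, Invent. Math. \textbf{62} (1981), 481--502.

\bibitem[KM]{KM} N.~M. Katz and B.~Mazur, \emph{Arithmetic moduli of elliptic curves}, Ann. of Math. Stud. \textbf{108}, Princeton Univ. Press, 1985.

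\bibitem[KZ]{KZ} W.~Kohnen and D.~Zagier, \emph{Values of $L$-series of modular forms at the center of the critical strip}, Invent. Math. \textbf{64} (1981), 175--198.

\bibitem[La]{La} M.~Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES \textbf{26} (1965).

\bibitem[Lo]{Lo} J.~H. Loxton, \emph{On the maximum modulus of cyclotomic integers}, Acta Arith. \textbf{22} (1972), 69--85.

\bibitem[Me]{Me} L.~Merel, \emph{Bornes pour la torsion des courbes elliptiques sur les corps de nombres}, Invent. Math. \textbf{124} (1996), 437--449.

\bibitem[MS]{MS} L.~Merel and W.~Stein, \emph{The field generated by the points of small prime order on an elliptic curve}, Internat. Math. Res. Notices (2001), no.~20, 1075--1082.

\bibitem[Ne]{Ne} J.~Nekov\'a\v r, \emph{Some consequences of a formula of Mazur and Rubin for arithmetic local constants}, Algebra Number Theory \textbf{7} (2013), 1101--1120.

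\bibitem[NS]{NS} J.-L. Nicolas and J.-P. Serre, \emph{Formes modulaires modulo $2$: structure de l'alg\`ebre de Hecke}, C. R. Math. Acad. Sci. Paris \textbf{350} (2012), 449--454.

\bibitem[Pa]{Pa} P.~Parent, \emph{Bornes effectives pour la torsion des courbes elliptiques sur les corps de nombres}, J. Reine Angew. Math. \textbf{506} (1999), 85--116.

\bibitem[Pr]{Pr} \emph{Proportion of Hecke eigenforms with nonzero central $L$-values}, preprint, arXiv:2612.44066.

\bibitem[Ri]{Ri} K.~A. Ribet, \emph{Torsion points of abelian varieties in cyclotomic extensions}, appendix to a paper of N.~M. Katz and S.~Lang, Enseign. Math. \textbf{27} (1981), 315--319.

\bibitem[Se]{Se} J.-P. Serre, \emph{Divisibilit\'e de certaines fonctions arithm\'etiques}, Enseign. Math. \textbf{22} (1976), 227--260.

\end{thebibliography}

\end{document}
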